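\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Finding the Farthest Exactly:\\
Dynamic Diameter and Range Searching Beyond Partition Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give data structures for exact geometric queries in fixed dimension
$d$ that are polynomially faster than partition trees for every
sufficiently large $d$. With space $n^{1+\eta}$, the known structures for
farthest neighbors, halfspace counting, and hyperplane incidences take
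$n^{1-\Theta(1/d)}$ time per query. On a word RAM we obtain query time
$n^{1-\tau}$, where $\tau=\Theta(\eta\,d^{-3/4}\log^{-3/2}d)$, and
worst-case update time $n^\eta$, up to factors polynomial in the
coordinate length and $\log n$.

For hyperplane and sphere incidences, the points and queries are
arbitrary. For exact farthest neighbors and ball counting, either the
points or the query centers lie on an integer grid of side $n^\tau$;
the other side is arbitrary. For halfspace counting, the bound holds on
that grid and also for uniformly random points, where $n^{1-O(1/d)}$ is a
lower bound in the semigroup model. We also maintain an exact diameter
pair of points on a grid of side $n^{\tau/4}$, with worst-case update time
$n^{1-\tau/2}$ against an adversary that sees all earlier random choices.

The main step makes the polynomial method work for one query at a time.
We store sums of answers to many different queries and cancel the
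unwanted terms by reading a small part of the input.
\end{abstract}

\section{Introduction}

Many geometric computations repeatedly compare a query with a stored set
of vectors. They ask for the vector farthest from the query, for the
number of vectors beyond a given distance, or for the number on one side
of a hyperplane. A scan answers each question in linear time. A basic
problem of computational geometry is to determine how much of this scan
can be avoided as the dimension grows.

Let $P$ be a family of at most $n$ points in $\R^d$. A \emph{farthest
neighbor} of $q$ is a point of $P$ maximizing the distance to $q$, and a
\emph{diameter pair} is a pair of points of $P$ at maximum distance. A
\emph{counting query} asks for the number of points in a halfspace or a
ball. An \emph{incidence query} asks for the number of points on a
hyperplane or a sphere. We study these questions under insertions and
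deletions. The dimension is a constant, and our concern is its effect on
the exponent of $n$.

\paragraph{Why exact answers need a different method.}
Hajiaghayi and Monemizadeh~\cite{hm} maintain a factor-$c$ diameter pair,
for $1<c<\sqrt2$, with update exponent $2/c^2-1$. At $c=1+\varepsilon$
this exponent is $1-\Theta(\varepsilon)$, so the polynomial saving
disappears as the error tends to zero. Storing extreme points in
$\varepsilon^{-(d-1)/2}$ directions~\cite{ams92} also stops helping once
$\varepsilon<n^{-2/(d-1)}$. Below that error, the best known methods are
the exact ones.

\paragraph{Previous upper and lower bounds.}
With space $S$, partition trees answer halfspace counting and hyperplane
incidence queries in time about $n/S^{1/d}$~\cite{mat93,chan12}. Their
shallow versions give farthest neighbors in time about
$n/S^{1/\lceil d/2\rceil}$~\cite{mat92,am95}. Combined with Eppstein's
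reduction~\cite{epp95}, they maintain an exact diameter pair in amortized
time $n^{1-\Theta(1/d)}$. These exponents date from the early 1990s.

There is evidence that a saving of order $1/d$ is the limit.
Chazelle~\cite{chazelle} proved an essentially matching bound for simplex
range searching in the semigroup model. In the same model, halfspace
queries on uniformly distributed points need $n^{1-O(1/d)}$ time when the
space is at most $n^2$~\cite{bcp,amx}. Erickson~\cite{erickson} proved a
bound of this form for hyperplane queries in the partition-graph model.
None of these results covers a general RAM. This leads to the following
question.
\begin{center}
\fbox{\begin{minipage}{.9\linewidth}
With near-linear space, can exact geometric queries in dimension $d$ save
more than $O(1/d)$ in the exponent of a linear scan?
\end{minipage}}
\end{center}
We show that they can, by a factor of almost $d^{1/4}$.

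\subsection{Main results}

Fix $d\ge2$ and a rational $0<\eta\le1/2$. Our bounds use
\begin{equation}\label{eq:tau}
 H=\lceil C_0\,d^{3/4}\log^{3/2}d\rceil,\qquad \tau=\frac{\eta}{8H},
\end{equation}
where $C_0$ is an absolute constant. Coordinates and query coefficients
have at most $B$ bits. The symbol $\PP$ denotes a factor
$\poly_{d,\eta}(B,\log(2nt/\delta))$. In the next three theorems, all
answers during the first $t$ updates are correct with probability at least
$1-\delta$. This holds for any number of queries, and against an adversary
that sees every previous random choice. The \emph{grid of side $U$} is
$\{0,1,\ldots,\lfloor U\rfloor\}^d$.

\begin{theorem}[Exact queries beyond partition trees]\label{thm:main}
There are fully dynamic structures with space $n^{1+\eta}\PP$, worst-case
update time $n^\eta\PP$, and worst-case query time $n^{1-\tau}\PP$ for the
following problems.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
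\item For arbitrary points, count those on an arbitrary query hyperplane
or sphere, and report one if there is one.
\item For points on the grid of side $n^\tau$, count those in an arbitrary
halfspace or ball, and find exact farthest and nearest neighbors of an
arbitrary query point.
\item For arbitrary points and a query point on that grid, count the points
within any given distance of it, and find its exact farthest and nearest
neighbors.
\item For arbitrary points and an arbitrary query point, find a
factor-$(1+n^{-\tau})$ farthest neighbor.
\end{enumerate}
\end{theorem}

For fixed $\eta$, the grid has $n^{\tau d}=n^{d^{1/4-o(1)}}$ points, far too
many to tabulate. The next theorem drops the grid from halfspace counting
and charges instead for points very close to the boundary.

\begin{theorem}[Exact halfspace counting]\label{thm:halfspace}
For points in $[0,1]^d$, a structure with the same space and update time
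counts the points in any halfspace exactly in time
$(n^{1-\tau}+n^{2\tau}k)\PP$. Here $k$ is the number of points within
distance $2\sqrt d\,n^{-4\tau}$ of the bounding hyperplane. If $P$ consists
of $n$ independent uniform points, truncated to $B\ge\log n$ bits, then
with probability $1-o(1)$ every halfspace takes time $n^{1-\tau}\PP$.
\end{theorem}

Thus, for large $d$, the lower bounds of~\cite{bcp,amx,erickson} do not
extend to the word RAM. Our structures subtract stored values and work
with the bits of a query, which those models do not allow.

\begin{theorem}[Fully dynamic exact diameter]\label{thm:diameter}
For points on the grid of side $n^{\tau/4}$, an exact diameter pair can be
maintained with worst-case update time $n^{1-\tau/2}\PP$ and space
$n^{1+\eta}\PP$. The stored pair is reported in constant time.
\end{theorem}

\begin{table}[t]
\centering\small
\begin{tabular}{@{}llcc@{}}
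\toprule
Exact problem & Inputs covered here & Previous saving & This work\\
\midrule
Incidence counting & arbitrary & $\Theta(1/d)$ & $d^{-3/4-o(1)}$\\
Halfspace counting & grid or uniform points & $\Theta(1/d)$ & $d^{-3/4-o(1)}$\\
Farthest or nearest neighbor & grid points or grid queries & $\Theta(1/d)$ & $d^{-3/4-o(1)}$\\
Diameter update & grid points & $\Theta(1/d)$ & $d^{-3/4-o(1)}$\\
\bottomrule
\end{tabular}
\caption{A saving of $\sigma$ means time $n^{1-\sigma}$. Space is
$n^{1+\eta}$ with $\eta$ fixed. The previous bounds apply to all real
inputs.}
\end{table}

\paragraph{Evaluating many polynomials at one point.}
The geometric results follow from a general data structure. A polynomial
in $N$ Boolean variables can be tabulated in space $2^N$, or evaluated
monomial by monomial. We do much better than both when many polynomials of
low degree are queried together.

\begin{theorem}[Online evaluation of many polynomials]\label{thm:poly}
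There is an absolute constant $C$ with the following property. Fix an
integer $\ell\ge3$. Let $N=\ell m$, let $K\ge m$, and put
\[
 G=\exp\bigl(C\sqrt{NK}\log^{3/2}\ell\bigr).
\]
Any $g\ge G$ multilinear polynomials in $N$ variables, with degree at most
$K$ and $\beta$-bit integer coefficients, can be preprocessed
deterministically in time $gG\poly_\ell(N,\beta,\log g)$. Afterwards, all
$g$ values at any $b\in\{0,1\}^N$ can be computed in time
$g\,\ell^{Cm}\poly_\ell(N,\beta,\log g)$.
\end{theorem}

\paragraph{What is not improved.}
The bounds beat partition trees only for large $d$. For exact inequality
queries we do not handle the worst case in which points and queries both
have full precision. We also do not improve the exponent of~\cite{hm} at
a fixed $c>1$. Section~\ref{sec:limits} discusses these limits.

\subsection{Related work}

\paragraph{The polynomial method.}
Abboud, Williams, and Yu~\cite{awy}, Alman and Williams~\cite{aw}, and
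Alman, Chan, and Williams~\cite{acw} represent a group of points by a
probabilistic polynomial. They evaluate these polynomials by matrix
multiplication, which needs many queries in advance. We use their grouping
and their idea of obtaining low degree from concentration. Kedlaya and
Umans~\cite{ku} give an online structure for a single polynomial, but
their space bound for a multilinear polynomial is at least $2^N$. Online
Orthogonal Vectors is studied in~\cite{ggks}.

\paragraph{Storing sums of answers.}
Recovering one term of a stored sum from side information is the principle
of coded caching~\cite{mn}. Our decoding identity is a variant of the
convexity construction of Alon, Moitra, and Sudakov~\cite{ams12}, which was
applied to coded caching in~\cite{std}. Alman and Vassilevska
Williams~\cite{av} recently combined shared and private products to compute
selected entries of a thin matrix product, and this motivated our use of
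shared sums. Our additions are a memory layout with few large blocks and a
composition that reuses the positions within a block. The layout uses bit
sampling~\cite{im}, and decoding follows the pattern of Yates's
algorithm~\cite{yates}.

\paragraph{Geometric and dynamic reductions.}
Reducing an inequality to equalities, one binary scale at a time, is a
standard device~\cite{hp,vw}. The matchings used for
Theorem~\ref{thm:diameter} are taken from~\cite{hm}.

\section{Our approach and techniques}

The proof has three steps. We first describe the data structure, which
involves no input geometry, and then the way geometry enters.

\subsection{One stored number serves many queries}

Suppose we have many data vectors $x_p\in\Z^D$, called \emph{rows}, and a
list of possible query vectors $y_u$. A query asks for $\ip{x_p}{y_u}$ for
all $p$. Index the rows by the points of a cube, and the queries by nearly
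orthogonal sign vectors. Store the convolution
\[
 W_z=\sum_u\ip{x_{z-u}}{y_u}.
\]
The answer for row $p$ is one term of $W_{p+u}$. If $\ip pu\ge0$, every
other term comes from a row unusually well aligned with $u$. We choose the
cube so that such rows form only about a $1/D$ fraction of it. The query
can then read them in full and subtract their contribution.

\subsection{Reusing the positions within a block}

This scheme needs more rows than there are possible queries, and its
decoding is slow. We therefore apply it to only $\ell$ query bits at a
time, with $\ell$ constant. Using fresh rows for each of the $N/\ell$
applications would still need too many rows.

Instead, we arrange the table so that a query reads a few whole blocks.
Every position within a block is then read, whatever the query. Those
positions can serve as rows again in the next application. Only the number
of blocks is multiplied from one application to the next, and this number
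gives the factor $G$ in Theorem~\ref{thm:poly}.

\subsection{Inner products have low degree}

Divide the points into groups of size $s$. To count incidences within a
group, it is enough to work modulo a random prime of size $s^{O(1)}$. The
query then has $N=O(d\log s)$ bits. Each Fourier character of an inner
product is the exponential of a linear form in these bits, with
coefficients defined modulo one. Random representatives of the
coefficients make the form small, so a Taylor polynomial of degree
$K=O(\sqrt d\log s)$ suffices. Since $\sqrt{NK}=O(d^{3/4}\log s)$, we save
a factor $\sqrt s$ on about $s^{d^{3/4}}$ points.

\section{Model and notation}

We use a word RAM with $\Theta(\log(2nt))$-bit words that can draw a uniform
integer from a word-sized range. A \emph{$B$-bit number} is an integer
multiple of $2^{-B}$ of absolute value at most $2^B$. A sphere or ball is
given by its center and squared radius.

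The set starts empty and never has more than $n$ points. An insertion
returns a handle, and a deletion supplies one. Distinct handles may have
equal coordinates. The adversary chooses each operation knowing the entire
past, but not the random choices that will be made during that operation.

We write $\log$ for the binary logarithm and $[\,\cdot\,]$ for the
indicator of a statement. Constants in $O(\cdot)$ are absolute in
Sections~\ref{sec:blocks}--\ref{sec:predicates}, unless a subscript says
otherwise. In Section~\ref{sec:dynamic} they may depend on $d$ and $\eta$.
Capacities below a constant depending on $d$ and $\eta$ are handled by
exhaustive search.

\section{Shared sums and their block layout}\label{sec:blocks}

This section constructs the constant-size scheme. Regard an element of
$\Z^I\otimes\Z^S$ as $S$ \emph{blocks} of $I$ integers. For a list $\Gamma$
of block indices, let $\Pi_\Gamma:\Z^S\to\Z^{|\Gamma|}$ select those
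indices. The lemma encodes $IT$ rows so that a query reads only $R$
integers per row. We need no bound on $I$.

\begin{lemma}[A block scheme]\label{lem:block}
Let $\ell\ge3$, $1\le D\le2^\ell$, and $\lambda=\max\{1,\ln D\}$. Let
$y_j\in\Z^D$ be given for each $j\in\{0,1\}^\ell$. There are positive
integers $I,T,S,R$ with
\[
 \ln(TSD)=O(\sqrt{\ell\lambda}\log\ell),\qquad R=O(\ell\log\ell),
\]
and a linear map $E:\Z^I\otimes\Z^T\otimes\Z^D\to\Z^I\otimes\Z^S$ with the
following property. For each $j$, there are a list $\Gamma_j$ of $RT$ block
indices and a linear map $\Delta_j:\Z^I\otimes\Z^{RT}\to\Z^I\otimes\Z^T$
such that
\begin{equation}\label{eq:scheme}
 \Delta_j\,(\id\otimes\Pi_{\Gamma_j})\,E
   =\id\otimes\id\otimes y_j^{\mathsf T}.
\end{equation}
\end{lemma}

\begin{proof}
We first give the decoding identity. We then group the values it uses into
a small number of arrays, called \emph{segments}, and cut these into blocks.

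\paragraph{Parameters, labels, and rows.}
Set
\[
 M=\lceil\sqrt{\ell/\lambda}\rceil,\qquad
 r=\lceil6(M+1)\lambda\rceil,\qquad L=3r(M+1).
\]
Since $1\le\lambda\le\ell$, we have $M+1\le3\sqrt{\ell/\lambda}$,
$r\le19\sqrt{\ell\lambda}$, and $18\ell\le L\le171\ell$.

Choose $u_j\in\{-1,1\}^L$ with $|\ip{u_j}{u_{j'}}|\le L/2$ for $j\ne j'$.
Such vectors exist: by Hoeffding's inequality, a random choice fails with
probability at most $4^\ell e^{-L/8}<1$. Let $\mathcal U=\{\pm u_j\}$, and
write $y_u=y_j$ for $u=\pm u_j$. Distinct labels $u,u'\in\mathcal U$
satisfy $\ip u{u'}\le L/2$.

Let $\Omega=\{-M,\ldots,M\}^L$. Call coordinate $i$ of $p\in\Omega$
\emph{outer} if $|p_i|\ge M-1$. A uniform point has at most
$4L/(2M+1)\le8r$ outer coordinates in expectation. Hence the set $\Omega'$
of points with at most $16r$ outer coordinates has size at least
$|\Omega|/2$. Put $I=|\Omega'|$. Consider $I$ rows $x_p\in\Z^D$, indexed by
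$p\in\Omega'$, and put $x_p=0$ for all other $p\in\Z^L$.

\paragraph{The decoding identity.}
For $z\in\Z^L$ and $u\in\mathcal U$, define
\[
 W_z=\sum_{u'\in\mathcal U}\ip{x_{z-u'}}{y_{u'}},\qquad
 C_u=\{p\in\Omega:\ip pu\ge L/2\}.
\]
Fix $j$ and $p\in\Omega'$, and choose $u=\pm u_j$ with $\ip pu\ge0$. Then
\begin{equation}\label{eq:decode}
 \ip{x_p}{y_j}=W_{p+u}-\sum_{u'\ne u}\ip{x_{p+u-u'}}{y_{u'}}.
\end{equation}
Each index in the last sum satisfies
\[
 \ip{p+u-u'}u=\ip pu+L-\ip{u'}u\ge L/2.
\]
It therefore lies in $C_u$ or indexes a zero row. So all $I$ answers to
query $j$ are integer linear combinations of two kinds of values, taken
for both $u=u_j$ and $u=-u_j$: the sums $W_z$ with $z\in\Omega'+u$, and the
entries of the rows indexed by $C_u$.

\paragraph{Segments of sums.}
For $\sigma\in\{-1,0,1\}^L$ with at most $16r$ nonzero entries, let
$Z_\sigma$ consist of the $z\in\Z^L$ with
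\[
 |z_i|\le M-1\ \text{ if }\sigma_i=0,\qquad
 \sigma_iz_i\in\{M,M+1\}\ \text{ if }\sigma_i\ne0.
\]
These sets are disjoint, and there are at most $(2L+1)^{16r}$ of them.
Store one segment $(W_z)_{z\in Z_\sigma}$ for each.

Let $z=p+u$ with $p\in\Omega'$. If $|z_i|\ge M$, then $i$ is an outer
coordinate of $p$ and $z_i$ has sign $u_i$. Thus $z\in Z_\sigma$ for a
pattern with $\sigma_i\in\{0,u_i\}$ for all $i$. Conversely, every such
$Z_\sigma$ is contained in $\Omega+u$. The required sums for label $u$
therefore lie in segments of total length at most $|\Omega|$.

\paragraph{Segments of rows.}
A \emph{filter} is a set
\[
 F=\{p\in\Omega:v_a(p_{i_a}-\theta_a)>0\text{ for }a=1,\ldots,r\},
\]
where $i_a\in\{1,\ldots,L\}$, $v_a\in\{-1,1\}$, and $\theta_a$ is one of the
$2M+2$ half-integers between $-M-\frac12$ and $M+\frac12$. There are at most
$(4L(M+1))^r$ filters. For each, store the segment $(x_p)_{p\in F}$, which
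has $D|F|$ integers.

We show that $C_u$ has a cheap cover by filters. Draw all $i_a$ and
$\theta_a$ independently and uniformly, and set $v_a=u_{i_a}$. Exactly
$M+1+u_ip_i$ thresholds $\theta$ satisfy $u_i(p_i-\theta)>0$. Hence
\[
 \Pr[p\in F]=2^{-r}\Bigl(1+\frac{\ip pu}{L(M+1)}\Bigr)^r.
\]
Since $\ln(1+x)\ge2x/3$ on $[0,1/2]$, every $p\in C_u$ lies in $F$ with
probability at least
\[
 \alpha=2^{-r}e^{r/(3(M+1))}\le1.
\]
For a uniform $p\in\Omega$, the inequality $1+x\le e^x$ and Hoeffding's
lemma give
\[
 \frac{\mathbb E|F|}{|\Omega|}
 \le2^{-r}\,\mathbb E_p\exp\Bigl(\frac{r\ip pu}{L(M+1)}\Bigr)
 \le2^{-r}e^{r^2/(2L)}
 =\alpha\,e^{-r/(6(M+1))}\le\frac\alpha D.
\]
Put $\Xi=\ln(4|\Omega|)$ and draw $\lceil\Xi/\alpha\rceil\le2\Xi/\alpha$
independent filters. They fail to cover $C_u$ with probability at most
$|\Omega|e^{-\Xi}=1/4$. By Markov's inequality, their total size exceeds
$4\Xi|\Omega|/D$ with probability at most $1/2$. Fix an outcome on which
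neither event occurs. The rows indexed by $C_u$ then lie in segments of
total length at most $4\Xi|\Omega|$.

\paragraph{Cutting segments into blocks.}
Let $T$ be the total number of segments, so that $\ln T=O(r\log L)$. For its
two labels together, a query needs at most $T$ distinct segments. Their
total length is at most $(2+8\Xi)|\Omega|\le(4+16\Xi)I$.

Split the $IT$ input rows into $T$ sets of $I$ rows, and apply the
construction to each set. Concatenate the $T$ copies of each segment. Cut
the result into blocks of $I$ integers, padding the last block with zeros.
This defines $E$. A segment of length $h$ occupies at most $Th/I+1$ blocks,
so a query needs at most $(5+16\Xi)T$ blocks. Take
$R=\lceil5+16\Xi\rceil=O(\ell\log\ell)$, and pad the list of needed blocks
by repetitions to obtain $\Gamma_j$. Equation~\eqref{eq:decode}, applied to
each set of rows, defines $\Delta_j$.

Each segment has length at most $D|\Omega|\le2DI$, so $S\le2DT^2$. Finally,
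$\ln D\le\lambda\le\sqrt{\ell\lambda}$. This gives the bound on $\ln(TSD)$.
\end{proof}

The labels and covers can be found by exhaustive search. For the $0/1$
vectors used below, this takes time depending only on $\ell$.

\section{Evaluating many polynomials at one point}\label{sec:poly}

We now compose the block scheme with itself. What makes this possible is
that the right side of~\eqref{eq:scheme} acts as the identity on $\Z^I$.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Split the variables into $m$ sets of $\ell$ variables, and write a query as
$b=(b^1,\ldots,b^m)$. The \emph{profile} of a monomial is the sequence
$(k_1,\ldots,k_m)$ of its degrees in these sets. There are at most
$(\ell+1)^m$ profiles. We treat each separately and add the results.

\paragraph{One scheme for each local degree.}
For $0\le k\le\ell$ and $j\in\{0,1\}^\ell$, let $y_j^{(k)}$ list the values
at $j$ of the $\binom\ell k$ multilinear monomials of degree $k$. Apply
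Lemma~\ref{lem:block} to these vectors. Its parameter $\lambda$ is at most
$(k+1)\ln\ell$. The block length of a scheme can be replaced by any
multiple of it, by running copies side by side. We may therefore assume
that all $\ell+1$ schemes have the same block length $I=O_\ell(1)$.

Fix a profile with $\sum_ak_a\le K$. Let $E_a,T_a,S_a,D_a,R_a$ belong to the
scheme for degree $k_a$. By Cauchy--Schwarz and $m\le K$,
\[
 \sum_{a=1}^m\ln(T_aS_aD_a)
 =O\Bigl(\log^{3/2}\ell\sum_{a=1}^m\sqrt{\ell(k_a+1)}\Bigr)
 =O\bigl(\sqrt{NK}\log^{3/2}\ell\bigr).
\]
Also $m\le\sqrt{NK}$. For large enough $C$ we thus have
\begin{equation}\label{eq:sizes}
 \prod_aT_aS_aD_a\le\sqrt G,\qquad(\ell+1)^m\le\sqrt G.
\end{equation}
In particular, there are at most $G$ monomials of degree at most $K$.

\paragraph{Encoding.}
Divide the polynomials into batches of $I\prod_aT_a$, padding the last batch
with zero polynomials. Since $g\ge G$, the padded number of polynomials is
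$O_\ell(g)$. The coefficients of one batch, for the fixed profile, form a
tensor
\[
 X\in\Z^I\otimes\bigotimes_{a=1}^m\bigl(\Z^{T_a}\otimes\Z^{D_a}\bigr).
\]
Let $Y_a$ contract the factor $\Z^{D_a}$ with $y^{(k_a)}_{b^a}$. The desired
values are the entries of $Y_1\cdots Y_mX$.

Let $E_a$ act on the common factor $\Z^I$ and on $\Z^{T_a}\otimes\Z^{D_a}$,
leaving the other factors unchanged. Store
\[
 E_m\cdots E_1X\in\Z^I\otimes\Z^{S_1}\otimes\cdots\otimes\Z^{S_m}.
\]

\paragraph{Decoding.}
Let $\Pi_a$ and $\Delta_a$ be the selection and decoding maps of scheme $a$
for the query $b^a$. Read the stored entries selected by
$\Pi_1\cdots\Pi_m$. There are $I\prod_aR_aT_a$ of them. Then apply
$\Delta_m,\Delta_{m-1},\ldots,\Delta_1$, in this order.

The map $\Pi_a$ acts only on $\Z^{S_a}$, so it commutes with $\Delta_{a'}$
for $a'\ne a$. The result is therefore
\[
 (\Delta_1\Pi_1)\cdots(\Delta_m\Pi_m)\,E_m\cdots E_1X.
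\]
By~\eqref{eq:scheme}, the middle product $\Delta_m\Pi_mE_m$ equals $Y_m$.
This map acts only on $\Z^{D_m}$, so it commutes with $E_1,\ldots,E_{m-1}$.
Move it next to $X$ and repeat. We obtain $Y_1\cdots Y_mX$, as required.

\paragraph{Costs.}
The maps $E_a$ and $\Delta_a$ come from a finite list of integer matrices
depending only on $\ell$. Applying one costs $O_\ell(1)$ operations per
entry and lengthens the entries by $O_\ell(1)$ bits. During encoding, every
intermediate tensor has at most $I\sqrt G$ entries by~\eqref{eq:sizes}.
There are at most $g$ batches and $\sqrt G$ profiles, which gives the
preprocessing bound.

During decoding, the tensors never grow. Over all batches and profiles, the
number of entries read is
\[
 O_\ell(g)\,(\ell+1)^m\,O(\ell\log\ell)^m\le O_\ell(g\,\ell^{Cm}).
\]
There are $m$ decoding steps, which gives the query bound.
\end{proof}

\section{From polynomials to geometric predicates}\label{sec:predicates}

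This section builds a static structure for a small set of points. We treat
congruences first, then equalities, and then inequalities.

\subsection{A polynomial for a linear congruence}

\begin{lemma}[Random representatives give low degree]\label{lem:mod}
Let $Q\ge2$, $a\in\Z_Q^N$, $A\subseteq\Z_Q$, and $0<\gamma<1/2$. Put
\[
 \Theta=\ln(4Q/\gamma),\qquad K=\lceil35\sqrt{N\Theta}+2\Theta\rceil.
\]
There is a random multilinear polynomial $f$ of degree at most $K$ such
that, for every $b\in\{0,1\}^N$,
\[
 \Pr\Bigl[\,\bigl|f(b)-[\ip ab\bmod Q\in A]\bigr|>\gamma\Bigr]\le\gamma.
\]
Its coefficients are $O(N+\Theta)$-bit numbers, and it can be sampled in
time $Q\binom N{\le K}\poly(N,\Theta)$.
\end{lemma}

\begin{proof}
Fourier inversion on $\Z_Q$ gives
$[v\in A]=\sum_{\xi\in\Z_Q}c_\xi e^{2\pi\mathrm i\xi v/Q}$ with
$|c_\xi|\le1$. For each $\xi$ and $i$, let $\phi\in[0,1)$ be the fractional
part of $\xi a_i/Q$. Independently set $\theta_{\xi,i}=\phi$ with
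probability $1-\phi$, and $\theta_{\xi,i}=\phi-1$ otherwise. This variable
has mean zero and ranges over an interval of length one.

Put $X_\xi(b)=\sum_i\theta_{\xi,i}b_i$. On every outcome,
$X_\xi(b)\equiv\xi\ip ab/Q\pmod1$. For fixed $b$, Hoeffding's inequality
and a union bound show that
\[
 |X_\xi(b)|\le\sqrt{N\Theta}\quad\text{for all }\xi,
\]
except with probability $2Qe^{-2\Theta}\le\gamma$. Define
\[
 f_0(b)=\operatorname{Re}\sum_{\xi}c_\xi
        \sum_{k=0}^K\frac{(2\pi\mathrm iX_\xi(b))^k}{k!},
\]
and make it multilinear using $b_i^2=b_i$. On the preceding event, each
Taylor remainder is at most
\[
 \frac{(2\pi\sqrt{N\Theta})^{K+1}}{(K+1)!}
 \le\Bigl(\frac{2\pi e\sqrt{N\Theta}}{K+1}\Bigr)^{K+1}
 \le2^{-K}\le\frac\gamma{4Q},
\]
because $4\pi e<35$ and $K\ge2\Theta$. So $f_0(b)$ has error at most
$\gamma/4$.

The coefficients of $f_0$ have absolute value at most $Qe^{2\pi N}$. To
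obtain $f$, replace each by a dyadic number within $\gamma2^{-N-1}$. This
changes every value by at most $\gamma/2$. The powers of $X_\xi$ are expanded
by repeated multiplication by a linear form. Numbers of $\poly(N,\Theta)$
bits suffice throughout, which gives the sampling time.
\end{proof}

\subsection{Counting equalities in every group}

A \emph{bucket} has $s^H$ slots, divided into $s^{H-1}$ \emph{groups} of $s$
slots. Here $H$ is the integer in~\eqref{eq:tau}, and $s$ is an integer that
is sufficiently large in terms of $d$. A slot is empty or holds a vector of
dimension $d'=d+2$. In this section, $\PP$ stands for
$\poly_d(B',\log(s/\delta'))$.

\begin{proposition}[Equality counts]\label{prop:equal}
Let the stored vectors and queries have integer coordinates of at most $B'$
bits. Let $A$ be a set of at most $s^5$ integers of at most $B'$ bits. A
bucket can be preprocessed in time $s^{2H}\PP$ so that a query $y$ takes time
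$s^{H-1/2}\PP$. The query returns, for every group, the number of its vectors
$x$ with $\ip xy\in A$. With probability at least $1-\delta'$, all counts are
correct for all $y$ simultaneously.
\end{proposition}

\begin{proof}
If $B'>s$, a scan meets the bounds. Assume $B'\le s$. We describe one trial
and then amplify.

\paragraph{One trial.}
Choose a uniformly random prime $Q\in[s^8,2s^8]$. Let $b$ list the binary
digits of the residues $y_l\bmod Q$. Then
\[
 \ip xy\equiv\sum_{l,i}2^ix_l\,b_{l,i}\pmod Q
\]
is a linear form in $b$. Let $\ell=C_1d^2$, where $C_1$ is a large absolute
integer, and pad $b$ with zeros to length $N=\ell m$. For large $s$ we have
$N\le9d'\log s$.

For each stored vector, apply Lemma~\ref{lem:mod} with the set $A\bmod Q$ and
$\gamma=1/(20s)$. Add the polynomials within each group, and scale all of
them by one power of two to make the coefficients integers. Preprocess these
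$g=s^{H-1}$ polynomials by Theorem~\ref{thm:poly}. A query evaluates them,
undoes the scaling, and rounds each value to the nearest integer.

\paragraph{Parameter choices.}
Here $\Theta=O(\log s)$, so $\log s\le K=O(\sqrt d\log s)$. For large $C_1$,
\[
 m\le\frac{9d'\log s}{\ell}\le K,\qquad
 \ell^{Cm}\le s^{9Cd'(\log\ell)/\ell}\le\sqrt s.
\]
Moreover $\log G=O(d^{3/4}\log^{3/2}d\cdot\log s)$. Choose $C_0$
in~\eqref{eq:tau} so that $G\le s^{H-9}$. Then $g\ge G$, and
Theorem~\ref{thm:poly} applies. Since $\binom N{\le K}\le G$, sampling the
polynomials takes $s^H\cdot2s^8\cdot G\,\PP\le s^{2H}\PP$ time. Encoding them
takes $gG\,\PP\le s^{2H}\PP$ time. A query takes
$g\sqrt s\,\PP=s^{H-1/2}\PP$ time.

\paragraph{One event for all queries.}
Fix a query and a group. Reduction modulo $Q$ changes the count only if $Q$
divides one of at most $s^6$ nonzero integers $\ip xy-v$ with $v\in A$. Each
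has $O_d(s)$ bits, so there are $O_d(s^7)$ such primes. The interval
contains $\Omega(s^8/\log s)$ primes, so this happens with probability at
most $1/20$.

Given $Q$, all polynomials of the group have error at most $\gamma$, except
with probability $s\gamma=1/20$. Their sum then has error at most $1/20$.
The trial therefore returns the right count with probability at least $9/10$.

Run $O(d'B'+H\log s+\log(1/\delta'))$ independent trials, and return the
median for each group. A Chernoff bound and a union bound over the groups and
the $2^{O(d'B')}$ queries complete the proof.
\end{proof}

\subsection{Counting inequalities}

Call an inner product \emph{mixed} if, in each coordinate, one of its two
factors is an integer in $[0,s^2]$. The small factor may belong to the
stored vector in some coordinates and to the query in others. This
assignment is fixed before preprocessing.

\begin{proposition}[Inequality counts]\label{prop:ineq}
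For mixed inner products, Proposition~\ref{prop:equal} also holds with the
condition $\ip xy\ge0$ in place of $\ip xy\in A$.
\end{proposition}

\begin{proof}
Write $\ip xy=\sum_la_lv_l$, where $0\le a_l\le s^2$ and $|v_l|<2^J$ for
$J=B'+1$. Define
\[
 v_l^{(j)}=\lfloor v_l/2^j\rfloor,\quad
 e_l^{(j)}=v_l^{(j)}-2v_l^{(j+1)}\in\{0,1\},\quad
 z_j=\sum_la_lv_l^{(j)},\quad c_j=\sum_la_le_l^{(j)}.
\]
Then $z_0=\ip xy$ and $z_j=2z_{j+1}+c_j$, with $0\le c_j<\Lambda$ for
$\Lambda=d's^2+1$. In particular, $z_{j+1}\ge0$ implies $z_j\ge0$. Also
$v_l^{(J)}\in\{0,-1\}$, so $z_J\le0$. It follows that
\begin{equation}\label{eq:telescope}
 [z_0\ge0]=[z_J=0]+\sum_{j=0}^{J-1}[\,z_{j+1}<0\le2z_{j+1}+c_j\,].
\end{equation}
The integer
\[
 \Lambda z_{j+1}+c_j=\sum_la_l\bigl(\Lambda v_l^{(j+1)}+e_l^{(j)}\bigr)
\]
determines both $z_{j+1}$ and $c_j$. The $j$th indicator in the sum
in~\eqref{eq:telescope} says that this integer belongs to
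\[
 A=\{\Lambda z+c:\ 0\le c<\Lambda,\ z<0\le2z+c\},
 \qquad |A|\le\Lambda^2\le s^5.
\]
This integer is an inner product of two $d'$-dimensional vectors, one
computed from $x$ alone and the other from $y$ alone. The same is true of
$z_J$. Their coordinates have $O_d(B'+\log s)$ bits. Build the $J+1$
corresponding structures of Proposition~\ref{prop:equal}, each with failure
probability $\delta'/(J+1)$, and add their counts.
\end{proof}

\section{From static buckets to fully dynamic diameter}\label{sec:dynamic}

\subsection{Buckets and resource bounds}

Set $s=\lceil n^{2\tau}\rceil$. By~\eqref{eq:tau}, $s^H=O(n^{\eta/4})$. Place
the points in at most $\lceil n/s^H\rceil$ buckets, reusing empty slots
before opening a new bucket. An update changes one slot and rebuilds its
bucket with fresh random choices. The resulting bounds are as follows.
\begin{center}
\begin{tabular}{@{}ll@{}}
\toprule
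Worst-case update & $s^{2H}\PP\le n^{\eta/2}\PP$\\
Space & $\lceil n/s^H\rceil s^{2H}\PP\le n^{1+\eta/4}\PP$\\
Counts for all groups of all buckets
 & $\lceil n/s^H\rceil s^{H-1/2}\PP\le n^{1-\tau}\PP$\\
\bottomrule
\end{tabular}
\end{center}

Give each rebuild failure probability $\delta/t$. The contents of a bucket
are fixed before its random choices are drawn, and its success event covers
every query of the permitted length. A conditional union bound over the $t$
rebuilds therefore gives correctness against the adaptive adversary. All
numbers used below have $O(B+\log n)$ bits.

\subsection{Completing the query guarantees}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A hyperplane and a sphere are the zero sets of
\begin{align*}
 \ip ax-h&=\ip{(x,1,0)}{(a,-h,0)},\\
 \|x-q\|^2-\rho&=\ip{(x,\|x\|^2,1)}{(-2q,1,\|q\|^2-\rho)}.
\end{align*}
For (a), scale both vectors to integers and use
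Proposition~\ref{prop:equal} with $A=\{0\}$. To report a point, scan one
group with a positive count.

For (b), each product has a small factor: a coordinate of $x$, or one of the
constants $0$ and $1$. Multiply the other factors by a common power of two
to make them integers. The inner product is then mixed, and
Proposition~\ref{prop:ineq} applies. For (c), move the factor $-2$ from $q$
to $x$, so that the coordinates of $q$ are the small factors. The values of
each form lie on a known dyadic lattice. Strict and reversed inequalities
are therefore obtained by shifting $h$ or $\rho$ and taking complements.

To find a farthest neighbor in a nonempty bucket, use binary search for the
largest $\rho$ such that some point has $\|x-q\|^2\ge\rho$. This takes
$O(B+\log n)$ counting queries. Scan a group with a positive count, and take
the best point over all buckets. Nearest neighbors are symmetric.

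For (d), normalize each bucket when it is built. If all its points coincide,
any of them is an exact answer. Otherwise let $o$ be the lower corner of its
bounding box. Let $w$ be the power of two for which the longest side lies in
$(w/2,w]$. With $U=s^2$, store the grid points $\lfloor U(x-o)/w\rfloor$, and
find an exact farthest neighbor of $U(q-o)/w$ among them as in (b). In the
original scale, rounding moves each point by at most $\sqrt d\,w/U$. The
farthest distance from $q$ to the bucket is at least $w/4$. The returned point
thus attains at least a $1-8\sqrt d/U$ fraction of that distance. Since
$U\ge n^{4\tau}$, the best point over all buckets is a factor-$(1+n^{-\tau})$
answer for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:halfspace}]
Put $U=s^2$ and store $\widetilde x=\lfloor Ux\rfloor$ along with $x$. For the
halfspace $\ip ax\ge h$, use Proposition~\ref{prop:ineq} to count, in each
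group, the points satisfying
\[
 \ip a{\widetilde x}\ge Uh+\|a\|_1
 \qquad\text{and, separately,}\qquad
 \ip a{\widetilde x}\ge Uh-\|a\|_1.
\]
Since $|U\ip ax-\ip a{\widetilde x}|\le\|a\|_1$, the true count lies between
these two counts. If they agree, use their common value. Otherwise scan the
group.

A scanned group contains a point with $|\ip ax-h|\le2\|a\|_1/U$. That point
is within distance $2\sqrt d/U\le2\sqrt d\,n^{-4\tau}$ of the hyperplane. So
at most $k$ groups are scanned, in total time $sk\,\PP\le n^{2\tau}k\,\PP$.

For uniform points, take unit normals from a $1/n$-net of the sphere and
offsets from the multiples of $1/n$. This gives $O(n^d)$ slabs of width
$O(n^{-4\tau})$. For every query, one of them contains all the points counted
by $k$, even before truncation. Each slab meets the cube in volume
$O(n^{-4\tau})$. By Chernoff and union bounds, with probability $1-o(1)$ they
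all contain $O(n^{1-4\tau})$ points. Then $n^{2\tau}k=O(n^{1-2\tau})$ for every
halfspace.
\end{proof}

\subsection{Maintaining a diameter pair}

\begin{proof}[Proof of Theorem~\ref{thm:diameter}]
Squared distances are integers in $[0,dn^{\tau/2}]$. For each such integer
$\rho$, consider the graph joining distinct active points at squared distance
exactly $\rho$. Following~\cite{hm}, maintain a matching in this graph with the
invariant
\[
 \boxed{\text{No edge joins two unmatched points.}}
\]
Keep the unmatched points in the sphere-incidence structure of
Theorem~\ref{thm:main}(a).

To \emph{attach} a point $q$, search for an unmatched point at squared distance
$\rho$ from $q$. If one is found, match it with $q$ and remove it from the
structure. Otherwise insert $q$ into the structure. An insertion attaches the
new point. A deletion removes an unmatched point from the structure, or else
removes a matching edge and attaches its surviving endpoint. Each case
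preserves the invariant and uses at most one query and one update.

By the invariant, the matching for $\rho$ is nonempty exactly when some pair
has squared distance $\rho$. After each update, store an edge from the nonempty
matching with the largest $\rho$. It is a diameter pair. If all matchings are
empty, there are fewer than two points.

There are $O(n^{\tau/2})$ values of $\rho$; divide the failure probability
equally among them. The update time is
$n^{\tau/2}(n^{1-\tau}+n^{\eta/2})\PP\le n^{1-\tau/2}\PP$. The space is
$n^{1+\eta/4+\tau/2}\PP\le n^{1+\eta}\PP$.
\end{proof}

\section{Limits of the method}\label{sec:limits}

\paragraph{Precision on both sides.}
Reduction modulo a prime preserves equalities at any precision, but it does
not preserve order. Proposition~\ref{prop:ineq} needs a small factor in each
product. We do not know whether exact farthest-neighbor search or halfspace
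counting admits a saving of $\omega(1/d)$ for worst-case points and queries
that both have $\Theta(\log n)$-bit coordinates, with a constant independent
of $d$.

\paragraph{Constant approximation in high dimension.}
Our saving decreases with $d$, whereas the saving of~\cite{hm} at a fixed
$c>1$ does not. Whether the update exponent $2/c^2-1$ can be lowered in
unrestricted dimension remains open.

\paragraph{Constants and the exponent $3/4$.}
The block length $I$ is exponential in a polynomial of $d$, and we have not
estimated the first dimension in which partition trees are beaten. The
exponent $3/4$ is the average of $1$, from the length of the query, and $1/2$,
from the degree in Lemma~\ref{lem:mod}. We do not claim that it is optimal.

\end{document}
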